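\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Nc}{\mathcal N}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\SLE}{\mathrm{SLE}}

\title{Level lines of the discrete Gaussian free field without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

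\begin{document}

\maketitle

\begin{abstract}
We show that the zero level line of the discrete Gaussian free field converges to $\SLE_4$ along every uniformly elliptic sequence of planar triangulations on which the covariance converges to that of the continuum field. Neither periodicity nor stationarity is assumed. The main step is the height gap lemma, which Schramm and Sheffield proved for periodic lattices by constructing a local limit of the interface. We derive it instead from an exact sum rule, Fatou's theorem, and a bound on the number of pivotal boxes.

In particular, the result applies to $\Z^2$ with an arbitrary choice of diagonals, to almost every realization of uniformly elliptic i.i.d.\ conductances, and to acute triangulations with cotangent weights.
\end{abstract}

\section{Introduction}

This paper concerns the sign clusters of the discrete Gaussian free field (GFF) on planar graphs. On the metric graph, these are the clusters of the critical loop soup \cite{Lupu}, and exact formulas are available for them \cite{LW,ALS}. Bi, Gao, Nolin and Qian \cite{BGNQ} used such formulas to prove that the four-arm probability between radii $k$ and $n$ is of order $(k/n)^2$. The expected number of places where two large clusters come within lattice distance is therefore of order one. Passing to the discrete graph glues clusters of equal sign at these places, on all scales, and this has a macroscopic effect \cite{DWW,BGL}. It is natural to ask whether the outcome depends on the fine structure of the graph.

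For doubly periodic triangulations, Schramm and Sheffield \cite{SS09,SS13} showed that it does not: the interface between the two signs converges to $\SLE_4$. Their key result is the \emph{height gap lemma}, which says that the field averages to $+\lambda$ on one side of the interface and to $-\lambda$ on the other, where
\[
\lambda:=\sqrt{\pi/8}.
\]
They obtain $\lambda$ as an expectation under the local limit of the field, seen from a typical point of the interface. On a general graph there is no such local limit. The averages could a priori vary along the interface, and differ in absolute value on its two sides.

Our main result is that convergence of the covariance is enough. We consider triangulations of polygons $D_n$ approximating a Jordan domain $D$, with angles bounded from below and uniformly elliptic conductances. Such a sequence is called \emph{admissible} if its Green's functions converge to that of $D$; precise definitions are in Section~\ref{sec:setting}. The field has boundary values $+\lambda$ and $-\lambda$ on two complementary arcs, whose endpoints converge to distinct points $a,b\in\partial D$. We write $\gamma_n$ for the interface between the signs which joins these endpoints.

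\begin{theorem}\label{thm:main}
Along every admissible sequence, $\gamma_n$ converges in law to chordal $\SLE_4$ in $D$ from $a$ to $b$, for the uniform distance between curves modulo reparametrization.
\end{theorem}

We also obtain the height gap lemma in this generality.

\begin{theorem}\label{thm:gap}
Consider an admissible sequence, fix $t>0$ and $z\in D$, and explore $\gamma_n$ up to capacity time $t$. Let $h_n(z)$ be the conditional mean of the field at $z$ given the revealed values. Let $\omega_n(z)$ be the probability that the first revealed vertex hit by the random walk from $z$ is positive. Then
\begin{equation}\label{eq:gap}
h_n(z)-\lambda\,(2\omega_n(z)-1)\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:examples}
The interface converges to $\SLE_4$ in each of the following cases.
\begin{enumerate}[(i)]
\item The standard GFF on $\Z^2$, when connectivity is defined by adding one diagonal to each face, in an arbitrary deterministic way.
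\item The same model with i.i.d.\ conductances in a compact subset of $(0,\infty)$, for almost every environment. Here the boundary values are $\pm\lambda/\sqrt\sigma$, where $\sigma$ is the effective conductivity.
\item Arbitrary triangulations with angles in a compact subset of $(0,\pi/2)$ and cotangent weights.
\end{enumerate}
\end{corollary}

Only admissibility has to be checked, and it is classical in case (i). In cases (ii) and (iii), the Green's functions converge weakly by homogenization \cite{Kun} and by the convergence of finite elements \cite{Cia}. Discrete H\"older estimates \cite{Del,Che} make the convergence locally uniform off the diagonal.

The proof goes as follows. Two moments of the exploration martingale give a sum rule (Lemma~\ref{lem:sum}). It implies that if the absolute height along the interface is everywhere at least $\lambda$, or everywhere at most $\lambda$, then it equals $\lambda$. From the second statement, every small disc has a positive chance to contain a piece of contour with height at least $\lambda-\eps$ on one side. By symmetry we may take this side to be the positive one. A Cameron--Martin shift of bounded energy grafts such a piece onto the interface. If the height were below $\lambda$ on a set of positive harmonic measure, these grafts would make a positive harmonic function oscillate at arbitrarily small scales along a Brownian path, which is impossible. The danger is that a graft also attaches some large cluster. This is a four-arm event, and we control it by a soft analogue of the upper bound of \cite{BGNQ} (Lemma~\ref{lem:piv}).

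Finally, we comment on earlier work. The martingale argument which leads from the height gap to $\SLE_4$ is that of \cite{SS09}, and Lemma~\ref{lem:values} is a variant of an a priori estimate from that paper. Miller \cite{Mil} extended \cite{SS09} to Ginzburg--Landau fields, still on periodic lattices. Universality without periodicity is known for loop-erased walk \cite{YY}, dimers \cite{BLR} and the loop soup \cite{Pang}; to our knowledge it was not known for level lines. Comparing configurations through local modifications goes back to Aizenman and Grimmett \cite{AG}, and our use of Cameron--Martin shifts for this purpose is inspired by Gwynne and Miller \cite{GM}. We do need uniform ellipticity, so Poisson--Delaunay triangulations and random planar maps are not covered.

\section{Preliminaries}

\subsection{Setting}\label{sec:setting}

We fix $L\ge1$, on which all constants may depend. We write $B(x,r)$ for the closed Euclidean disc. Subsets of the plane are identified with the vertices they contain, and a discrete function is evaluated at a point by taking a nearest vertex. The phrase ``for large $n$'' allows $n$ to depend on all other parameters.

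\subsubsection*{Networks}
A \emph{network} is a triangulation of a simple polygon by finitely many straight triangles with angles at least $1/L$, together with conductances $c_e\in[0,L]$. We require that at least two edges of each triangle have $c_e\ge1/L$. Paths and adjacency refer to all edges, including those with $c_e=0$. Let
\[
\Ec(f,g):=\sum_{e=xy}c_e(f(x)-f(y))(g(x)-g(y)),\qquad \Delta f(x):=\sum_y c_{xy}(f(y)-f(x)),
\]
and $\Ec(f):=\Ec(f,f)$. Triangle by triangle, $\Ec(f)$ is comparable to the Dirichlet integral of the piecewise affine interpolation of $f$. Expanding the square on each edge gives
\begin{equation}\label{eq:ground}
\Ec(\chi h)=\sum_{e=xy}c_e\,h(x)h(y)(\chi(x)-\chi(y))^2-\sum_x\chi(x)^2h(x)\Delta h(x).
\end{equation}
The Green's function is the inverse of $-\Delta$ with zero boundary values.

A sequence of networks on polygons $D_n$ is \emph{admissible} if the following conditions hold.
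\begin{itemize}
\item The largest diameter of a triangle tends to $0$, and $\partial D_n$ converges uniformly, as a curve, to the boundary of a Jordan domain $D$.
\item Whenever $x_n\to x$ and $y_n\to y$ with $x\ne y$ in $D$, the Green's function at $(x_n,y_n)$ tends to $g_D(x,y)$. Here $g_D$ is the Dirichlet Green's function of $D$, with singularity $-\frac1{2\pi}\log|x-y|$.
\end{itemize}

\subsubsection*{The field and its interface}
The GFF $\varphi$ with given boundary values has density proportional to $e^{-\Ec(\varphi)/2}$. If $f$ vanishes on the boundary, then $\Ec(\varphi,f)$ is a centered Gaussian variable with variance $\Ec(f)$, and
\begin{equation}\label{eq:CM}
\text{the law of $\varphi+f$ has density $e^{\Ec(\varphi,f)-\Ec(f)/2}$ with respect to that of $\varphi$.}
\end{equation}
In particular, these laws are within $\Ec(f)^{1/2}$ in total variation, and $\Pb[\varphi+f\in A]\ge e^{-\Ec(f)}\Pb[\varphi\in A]^2$.

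Suppose that vertices are revealed one at a time, in an adapted way. Let $h_k$ be the harmonic extension of the values revealed after $k$ steps, and let $G_k$ be the Green's function of the remaining vertices. Then, for every vertex $z$ and every real $s$,
\begin{equation}\label{eq:mart}
\exp\big(s\,h_k(z)+\tfrac12s^2G_k(z,z)\big)\quad\text{is a martingale}.
\end{equation}

Now mark two boundary edges, with midpoints $a_n\to a$ and $b_n\to b$. Put $\varphi=\lambda$ on the left boundary arc $\partial^+$ and $\varphi=-\lambda$ on the right arc $\partial^-$. The \emph{interface} $\gamma_n$ is the polygonal curve from $a_n$ to $b_n$ through midpoints of edges with endpoints of opposite signs. One step of $\gamma_n$ crosses one triangle.

Let $V_k^\pm$ consist of $\partial^\pm$ and the vertices of sign $\pm$ in the first $k$ triangles, and let $V_k:=V_k^+\cup V_k^-$. Conditioning on the first $k$ steps amounts to conditioning on the signs in $V_k$. From now on, $h_k$ and $h^{(2)}_k$ are the harmonic extensions of $\varphi$ and $\varphi^2$ from $V_k$. For the complete interface we write $V^\pm$, $h_\infty$ and $h_\infty^{(2)}$.

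Let $\Cc^-$ be the negative cluster of $\partial^-$. Then $V^+$ consists of $\partial^+$ and the vertices on the left of $\gamma_n$ which are adjacent to $\Cc^-$. The region on the left of $\gamma_n$ is an increasing function of $\varphi$.

\subsubsection*{Isomorphism theorem}
We use the following consequence of Lupu's coupling \cite{Lupu}; see \cite[Proposition~2.4]{ALS}. The excursion measure gives a path $(x_0,\dots,x_j)$ between boundary points the mass $c_{x_0x_1}$ times the probability that the walk from $x_1$ follows the rest of the path.

\begin{lemma}\label{lem:iso}
Consider a GFF on a metric graph with nonnegative boundary values $\psi$. It can be coupled with a Poisson process of excursions so that it is positive along each of them. The intensity of the process is the excursion measure weighted by $\frac12\psi(x)\psi(y)$, where $x,y$ are the endpoints.
\end{lemma}

\subsection{Basic estimates}

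\begin{lemma}\label{lem:walk}
Along an admissible sequence, if $x_n\to x\in D$, the walk from $x_n$ stopped on $\partial D_n$ converges, up to time change, to Brownian motion from $x$ stopped on $\partial D$.
\end{lemma}

\begin{proof}
We start with a weak Beurling estimate. Let $\mathcal K\supset\partial D_n$ be a connected set of vertices within distance $d$ of a vertex $x$, where $d$ exceeds the mesh. For $\rho\ge 10d$, let $q(y)$ be the probability that the walk from $y$ leaves $B(x,\rho)$ before hitting $\mathcal K$. By the maximum principle, $q\ge q(x)$ along some path from $x$ to $B(x,\rho)^c$. Every circle around $x$ with radius in $(d,\rho/2)$ contains an arc joining this path to an edge of $\mathcal K$. So the Dirichlet integral of $q$ in $B(x,\rho/2)$ is at least $c\,q(x)^2\log(\rho/2d)$. It is at most $C$ by \eqref{eq:ground}, applied with a cutoff function. Hence $q(x)\lesssim(\log(\rho/d))^{-1/2}$.

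Next, let $B\subset D$ be a closed disc and $y\in D\setminus B$. The discrete Green's function with pole at $y$ is harmonic in $B$. Therefore any limit of the exit law from $B$ integrates $g_D(\cdot,y)$ as harmonic measure does. These integrals determine a measure on $\partial B$, so the exit laws converge. We apply this to successive exits from small discs, and use the Beurling estimate near $\partial D$.
\end{proof}

We will freely use the standard consequences of this lemma, of the Beurling estimate and of planarity (see e.g.\ \cite{YY}). Harnack's inequality holds at fixed scales for large $n$, and locally bounded discrete harmonic functions have harmonic subsequential limits. In subdomains with connected complement which converge in the Carath\'eodory sense, the following quantities converge to their continuum counterparts: harmonic measures of boundary arcs, Green's functions off the diagonal, and differences of Green's functions on the diagonal. In particular, for any disc $B\subset D$, sub-networks bounded by cycles which approximate $\partial B$ form an admissible sequence in $B$.

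\begin{lemma}\label{lem:values}
In every network, for all $k$, $x\in V_k$ and $s>0$,
\[
\Eb[\varphi(x)^2\mid\text{first $k$ steps}]\le C,\qquad \Pb[|\varphi(x)|\le s\mid\text{first $k$ steps}]\le Cs.
\]
In particular, the conditional expectation of $h_k^{(2)}$ is at most $C$ everywhere.
\end{lemma}

\begin{proof}
Let $m$ be the conditional mean of $\varphi$, which is harmonic off $V_k$. For an interior vertex $x\in V_k^+$, the conditional law of $\varphi(x)$ has a log-concave density $p$ on $[0,\infty)$. Integration by parts gives $-\Delta m(x)=p(0)$. The hazard rate of $p$ is nondecreasing, so $p(0)\le1/m(x)$.

Suppose that $M:=\max m$ is large. It is then attained at an interior $x\in V_k^+$. Some path of at most two edges with conductance at least $1/L$ leads from $x$ to $V_k^-$, with its middle vertex, if any, in $V_k^+$. We apply $-\Delta m\le 1/m$ at $x$ and then at the middle vertex. This gives $m\ge M-C/M$ at the end of the path, where $m\le0$, a contradiction. By symmetry $|m|\le C$, and log-concavity gives the bound on the second moment.

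Given all other values, $\varphi(x)$ is a Gaussian variable with variance of order one and some mean $\mu$, conditioned on its sign. Its density is at most $C(1+|\mu|)$. Now $\mu$ is an average over neighbors of $x$. At each neighbor, the field is $h_k$ plus a Gaussian variable of bounded variance. So $\mu$ has bounded conditional first moment, which proves the second bound.
\end{proof}

\section{Crossing estimate and sum rule}

In this section, we prove that the interfaces are tight and derive an identity for their limits.

\subsection{Crossing estimate}

The \emph{left boundary} of the domain slit by the first $k$ steps consists of the left arc and the left side of the curve.

\begin{lemma}\label{lem:cross}
For every $\eps>0$ there is $m_0=m_0(\eps,L)$ such that the following holds in every network and for every $k$. Let $Q$ be the part of the slit domain between two nested crosscuts with endpoints on the left boundary, at extremal distance $m\ge m_0$ from each other. Given the first $k$ steps, with probability at least $1-\eps$, $Q$ is crossed neither by the rest of the interface nor by a path of negative vertices. The symmetric statement holds on the right.
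\end{lemma}

\begin{proof}
We first pass to a discrete quadrilateral. Let $u$ be the extremal potential in $Q$, extended by $0$ on the side of the right boundary and by $1$ on the other side. Thus $\int|\nabla u|^2=1/m$. Define $v(x)$ by averaging $u$ over a neighborhood of the vertex $x$, of the size of the adjacent triangles and on its own side of the curve. By Poincar\'e's inequality, the energy of $v$ on the edges not crossed by the curve is $O(1/m)$.

The sets $\{u=0\}$ and $\{u=1\}$ are connected. If $Q$ can be crossed at all, their diameters are at least a constant times those of the triangles they meet. So $v$ is within $O(m^{-1/2})$ of $0$, respectively $1$, at the vertices next to them. We obtain connected vertex sets $S_0\supset V_k^-$ and $S_1$, the latter meeting $V_k^+$, with $v\le0.1$ on $S_0$ and $v\ge0.9$ on $S_1$. Either kind of crossing yields a negative path from $S_0$ to $S_1$. Unless $V_k^+$ already separates these two sets, the region between them is a quadrilateral whose other two sides $A,B$ are paths in $V_k^+$. Let $Z$ be the set of its interior vertices with $0.3<v<0.7$. It suffices to find a positive path from $A$ to $B$ through $Z$.

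Let $\mu$ be the mass of the excursions from $A$ to $B$ through $Z$. We claim that $\mu\gtrsim m$. Let $p$ be harmonic on $Z$, with $p=0$ on $B$ and $p=1$ elsewhere. Let $\chi\in[0,1]$ be a Lipschitz function of $v$, equal to $1$ on $[0.4,0.6]$ and supported in $(0.3,0.7)$. Applying \eqref{eq:ground} in the quadrilateral gives $\Ec(\chi p)\le C/m+\mu$. For each $t\in[0.45,0.55]$, a level line $\{v=t\}$ runs from $A$ to $B$, and $\chi p$ goes from $1$ to $0$ along it. Integrating over $t$ and summing over triangles $T$, we get
\[
0.1\le\sum_T\osc_T(v)\,\osc_T(\chi p)\lesssim\big(\Ec(\chi p)/m\big)^{1/2}.
\]
The claim follows.

Now condition on the values in $V_k$. Let $h^-$ be the harmonic function equal to $|\varphi|$ on $V_k^-$ and to $0$ on $V_k^+$. Let $\chi_0$ be a Lipschitz function of $v$, equal to $0$ below $0.2$ and to $1$ above $0.3$. The function $\chi_0h^-$ vanishes on $V_k$. By \eqref{eq:ground} and Lemma~\ref{lem:values}, its expected energy is $O(1/m)$. By \eqref{eq:CM}, we may replace $\varphi$ on $Z$ by $\varphi+h^-$ at an expected cost $O(m^{-1/2})$ in total variation.

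This new field has nonnegative boundary values. By Lemma~\ref{lem:values} and Markov's inequality, with probability $1-O(s)$ at least half of $\mu$ comes from excursions with both end values at least $s$. By Lemma~\ref{lem:iso}, the required path fails to exist with probability at most $Cm^{-1/2}+Cs+e^{-cs^2m}$. We choose $s$ small and then $m$ large.
\end{proof}

\subsection{Subsequential limits}\label{sec:limits}

Consider an admissible sequence. Map $D_n$ conformally to $\Hb$, sending $a_n,b_n$ to $0,\infty$. By Rad\'o's theorem, the inverse maps can be chosen to converge uniformly on the closure. We often leave these maps implicit.

Lemma~\ref{lem:cross} is Condition C2 of Kemppainen and Smirnov. Their theorem \cite[Proposition~2.6, Theorem~1.5, Corollary~1.7]{KS} states that, under this condition, the curves are tight jointly with their driving functions. Moreover, every subsequential limit $(\gamma,W)$ is a continuous curve generating the Loewner chain $(g_t)$ driven by $W$, and the convergence is locally uniform in the capacity parametrization. By Lemma~\ref{lem:cross} with $k=0$, a given boundary point other than $a,b$ is a.s.\ not on $\gamma$. So $\gamma\cap\partial D$ has zero harmonic measure.

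Fix $t,\bar W>0$. Let $\tau_n$ be the first step at which the capacity time exceeds $t$ or the driving function leaves $[-\bar W,\bar W]$. We pass to a subsequence and use Skorokhod's representation. We may then assume that the following objects converge a.s., in addition to the curves.
\begin{itemize}
\item The capacity time of $\tau_n$ converges to some $\tau$.
\item The real interval corresponding to the two sides of the stopped curve converges to an interval $I$. This interval has positive length and lies in a deterministic bounded set.
\item The functions $h_{\tau_n},h^{(2)}_{\tau_n}$ converge locally uniformly to harmonic functions $h,h^{(2)}$ on the slit domain.
\item The functions $h_\infty,h_\infty^{(2)}$ converge locally uniformly off $\gamma$, and the side of each component of $D\setminus\gamma$ converges. We keep the same notation for the limits.
\end{itemize}
The last two points use Lemma~\ref{lem:values} and Harnack's inequality.

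Since $h^2\le h^{(2)}$, the function $h\circ g_\tau^{-1}$ is the Poisson integral of a function $\xi$, with $\Eb\int_I\xi^2<\infty$. By Cauchy--Schwarz, the contribution of any boundary arc to $h$ is at most $(\omega h^{(2)})^{1/2}$, where $\omega$ is its harmonic measure. Hence $\xi\ge0$ a.e.\ to the left of $W_\tau$, $\xi\le0$ a.e.\ to the right, and $|\xi|=\lambda$ a.e.\ off $I$.

We also need to describe a typical point of $I$. Let $x$ be independent and uniform in a fixed large interval. Let $\Omega_n(\rho)$ be the preimage in the slit domain of the half-disc of radius $\rho$ around $x$. Cut the time interval into pieces of length $\kappa$. The sides of the corresponding arcs of $\gamma_n$ are mapped to boundedly many intervals. As $\rho\to0$, with probability tending to one, $x$ is at distance at least $\sqrt\rho$ from all their endpoints. By the length--area argument, some semicircle with radius in $(\rho,\sqrt\rho)$ has a preimage of length $O(|\log\rho|^{-1/2})$.

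Consequently, on $\{x\in I\}$, as $n\to\infty$ and then $\rho\to0$, the set $\Omega_n(\rho)$ shrinks in probability to the point $g_\tau^{-1}(x)\in\gamma$. The arc of $\gamma_n$ on its boundary is traced in a vanishing time interval. Almost surely, the limit point is not on $\partial D$.

\begin{lemma}[Sum rule]\label{lem:sum}
Let $e(x):=\xi(x)-\lambda\,\mathrm{sgn}(W_\tau-x)$. Then
\begin{equation}\label{eq:sum}
\Eb\bigg[\frac1{4\lambda}\Big(\int e\Big)^2+\int|x-W_\tau|\,(|\xi(x)|-\lambda)\,dx\bigg]=0.
\end{equation}
If a.s.\ $|\xi|\ge\lambda$ a.e., or if a.s.\ $|\xi|\le\lambda$ a.e., then a.s.\ $e=0$ a.e.
\end{lemma}

\begin{proof}
Write $W=W_\tau$ and $h_0(w)=\frac{2\lambda}\pi\arg w-\lambda$. Then $h-h_0$ is the imaginary part of
\begin{equation}\label{eq:expand}
\frac{2\lambda}\pi\log\frac{g_\tau(w)-W}{w}+\frac1\pi\int\frac{e(x)\,dx}{x-g_\tau(w)}
=-\frac{X}{\pi w}+\frac{4\lambda\tau-Y}{\pi w^2}+O(|w|^{-3}),
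\end{equation}
where $X:=2\lambda W+\int e$ and $Y:=\lambda W^2+\int xe(x)\,dx$. The error term is uniform in $L^2$.

For $w$ far from the hull, the decrease of the Green's function at $w$ is bounded. So \eqref{eq:mart} gives uniform exponential moments for $h_{\tau_n}(w)$, and its first two moments pass to the limit. The identity $\Eb h(w)=h_0(w)$ gives $\Eb Y=4\lambda\,\Eb\tau$. The variance of $h(iy)$ is the expected decrease of the Green's function, namely
\[
\frac1{2\pi}\,\Eb\log\frac{y\,|g_\tau'(iy)|}{\mathrm{Im}\,g_\tau(iy)}\sim\frac{2\,\Eb\tau}{\pi y^2}\qquad(y\to\infty).
\]
Thus $\Eb X^2=2\pi\,\Eb\tau=16\lambda^2\,\Eb\tau$. We get $\Eb[X^2/(4\lambda)-Y]=0$, which is \eqref{eq:sum}.

If $|\xi|\ge\lambda$, both terms in \eqref{eq:sum} are nonnegative, so $e=0$. If $|\xi|\le\lambda$, let $v:=\lambda-|\xi|\in[0,\lambda]$. On each side of $W$ we have $(\int v)^2\le2\lambda\int|x-W|v$, because for a given mass the right-hand side is smallest when $v=\lambda$ on an interval next to $W$. The two sides contribute to $\int e$ with opposite signs. So the first term in \eqref{eq:sum} is at most $\frac12\int|x-W|v$, while the second equals $-\int|x-W|v$. Hence $v=0$.
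\end{proof}

\section{Height gap}

Thanks to the sum rule, it is enough to bound the height from below. We state this bound for the complete interface, where monotonicity in $\varphi$ is available.

\begin{proposition}\label{prop:lower}
Let $(\gamma,h_\infty)$ be a subsequential limit, and let $\beta$ be an independent Brownian motion from $z\in D$. Almost surely on the event that $z$ is on the left of $\gamma$ and $\beta$ hits $\gamma$ before $\partial D$, the limit of $h_\infty(\beta)$ at the hitting time is at least $\lambda$.
\end{proposition}

The limit exists because $h_\infty$ is nonnegative and harmonic on the left of $\gamma$. We deduce the theorems in Section~\ref{sec:thms}, collect three tools in Section~\ref{sec:tools}, and prove the proposition in Section~\ref{sec:lower}.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}}\label{sec:thms}

\begin{proof}[Proof given Proposition~\ref{prop:lower}]
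We use the notation of Section~\ref{sec:limits}. Apply Lemma~\ref{lem:cross} to half-annuli around $x$, and then Fubini's theorem. This shows that a.s., for a.e.\ $x\in I$ with $x<W_\tau$, the rest of $\gamma$ avoids some neighborhood of the prime end $x$.

Run a Brownian motion $\beta$ in the slit domain, and suppose that it exits at such an $x$. Then $h(\beta)\to\xi(x)$. A final segment of $\beta$ lies on the left of $\gamma$ and ends at an interior point of $D$. Proposition~\ref{prop:lower}, applied to all rational starting points, gives $\lim h_\infty(\beta)\ge\lambda$.

Let $q(w)$ be the probability that a Brownian motion from $w$ leaves the above neighborhood before hitting $\gamma[0,\tau]$. Cauchy--Schwarz, applied in the discrete domains, gives
\[
|h-h_\infty|\le \sqrt q\,\Big(\sqrt{h^{(2)}}+\sqrt{h^{(2)}_\infty}\Big).
\]
Along $\beta$, the function $q$ tends to $0$, while $h^{(2)}$ and $h_\infty^{(2)}$ have finite limits. Hence $\xi(x)\ge\lambda$. By symmetry $|\xi|\ge\lambda$ a.e., and Lemma~\ref{lem:sum} gives $e=0$. In other words,
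\begin{equation}\label{eq:hform}
h(w)=\frac{2\lambda}\pi\arg(g_\tau(w)-W_\tau)-\lambda.
\end{equation}

For all but countably many $\bar W$, the time $\tau$ is the minimum of $t$ and the exit time of $W$ from $[-\bar W,\bar W]$. For $w$ far away, \eqref{eq:hform} is then a martingale in $t$, as a limit of uniformly integrable martingales. By \eqref{eq:expand}, $W_t$ and $W_t^2-4t$ are continuous local martingales. By L\'evy's theorem, $W/2$ is a standard Brownian motion, so $\gamma$ is an $\SLE_4$. The subsequence was arbitrary, which proves Theorem~\ref{thm:main}. Since $\SLE_4$ a.s.\ neither hits nor swallows $z$, letting $\bar W\to\infty$ in \eqref{eq:hform} gives \eqref{eq:gap}.
\end{proof}

\subsection{A toolbox}\label{sec:tools}

The \emph{bump} of a compact set, with width $d$, is the function equal to $1$ within distance $d$ of the set, equal to $0$ beyond distance $2d$, and discrete harmonic in between. Suppose that the set and the width are obtained from fixed ones by scaling and translation. For large $n$, the bump $f$ then satisfies $\Ec(f)\asymp1$ and $\sum|\Delta f|=2\Ec(f)$. Write $\varphi$ as $h_\infty$ plus a zero-boundary field. Lemma~\ref{lem:values} gives
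\begin{equation}\label{eq:bump}
\Eb\big[\Ec(\varphi,f)^2\mid\gamma_n\big]\le C.
\end{equation}
Moreover, $\Eb[\Ec(\varphi,f)\mid\gamma_n]=0$ when the support of $f$ avoids $V^+\cup V^-$.

Our first tool says that there are few pivotal boxes.

\begin{lemma}\label{lem:piv}
Let $\Psi$ be a bounded increasing function of $\varphi$. Let $f,f_1,\dots,f_k\ge0$ vanish on the boundary, with $\sum f_i\le f$ and $\Ec(f_i)\in[1/H,H]$. Then, for every $M>0$,
\[
\sum_{i=1}^k\Eb\big[\Psi(\varphi)-\Psi(\varphi-Mf_i);\ |\Ec(\varphi,f_i)|\le H\big]\le C(M,H)\,\Eb[\Psi(\varphi)\,\Ec(\varphi,f)].
\]
\end{lemma}

\begin{proof}
Write $\varphi=\varphi^\perp+sf_i$, where $s=\Ec(\varphi,f_i)/\Ec(f_i)$ is independent of $\varphi^\perp$. Let $p$ be the Gaussian density of $s$. Given $\varphi^\perp$, the function $\Psi$ is increasing in $s$. Integration by parts gives
\[
\Eb[\Psi\,\Ec(\varphi,f_i)]=\Eb\int p(s)\,d\Psi(s).
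\]
On the other hand, the $i$-th term of the sum is at most
\[
\Eb\int\bigg(\int_s^{s+M}p(s')\mathbf 1_{|s'|\le H^2}\,ds'\bigg)d\Psi(s)\le C(M,H)\,\Eb\int p(s)\,d\Psi(s).
\]
The first formula also shows that $\Eb[\Psi\,\Ec(\varphi,g)]\ge0$ for every $g\ge0$. We conclude by taking $g=f-\sum f_i$.
\end{proof}

The second tool provides paths which change sign under a large shift. A path \emph{follows} a curve with tolerance $d$ if the two can be parametrized so as to stay within distance $d$.

\begin{lemma}\label{lem:tube}
Fix a polygonal curve $\Gamma_0$ and $\delta,\eta>0$. For all sufficiently large $M$, the following holds. Let $r>0$, and let $\Gamma$ be a translate of $r\Gamma_0$ whose closed $\delta r$-neighborhood lies in $D$. Suppose that its initial point $w$ is on the left of $\gamma_n$, with $2\delta r\le\dist(w,\gamma_n)\le r/\delta$. Then for large $n$, given $\gamma_n$, with probability at least $1-\eta$ there is a path in $\{\varphi<M\}$ which follows $\Gamma$ with tolerance $\delta r$, until $\Gamma$ ends or the path reaches $V^+$. The same holds for $\{\varphi>-M\}$.
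\end{lemma}

\begin{proof}
Condition on the values in $V^+$, and extend $\psi:=M-\varphi$ to the metric graph on the left of $\gamma_n$. Let $\Nc$ be the closure of the union of the clusters of $\{\psi<0\}$ which touch the boundary. Given $\Nc$, the field $\psi$ on the complement is a GFF. Its boundary values are $(M-\varphi)^+$ on $V^+$ and $0$ on $\partial\Nc$.

Let $\mathsf H$ be the harmonic extension of these values, set to $0$ on $\Nc$, and let $\ell:=M-\mathsf H\ge0$. Since $\psi\le0$ on $\Nc$, the conditional mean of $\mathsf H$ is at least $M-h_\infty$. So $\Eb[\ell(x)\mid\gamma_n]\le C$ for every $x$.

Let $S:=B(w,\delta r/4)$. By Lemma~\ref{lem:walk}, a walk from any $x\in S$ follows $\Gamma$ in the required sense with probability at least some $q>0$. If we weight it by its exit value and discard it on hitting $\Nc$, the resulting mass is at least $Mq-\ell(x)$.

Let $\alpha(x)$ be the mass of the initial parts of excursions which avoid $\Nc$ and first hit $S$ at $x$, weighted by their starting value. Define $\alpha_0$ in the same way with $\Nc=\emptyset$ and weight $M$. Then $\alpha\le\alpha_0$, and $\sum\alpha_0\le CM$ because $S$ has bounded capacity. Decomposing the walk from $w$ at its last visit to $S$ gives $\mathsf H(w)\le C\sum\alpha$. Thus the excursions which contain a suitable path have intensity at least
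\[
\frac12\sum_x\alpha(x)(Mq-\ell(x))\ge cM\,\mathsf H(w)-\sum_x\alpha_0(x)\ell(x).
\]
By Markov's inequality, this is at least $c'M^2$ with conditional probability $1-O(M^{-1/2})$. Lemma~\ref{lem:iso} concludes the proof for $\{\varphi<M\}$. The field $M+\varphi$ dominates a GFF with boundary values $M$, to which the same argument applies with $\Nc=\emptyset$.
\end{proof}

The third tool provides the piece of contour that will be grafted. A \emph{blueprint} in the unit disc $\D$ consists of the following data, with rational coordinates:
\begin{itemize}
\item a closed disc $U$, a point $w^+$ in its interior, another point $w^-$, and $\delta>0$;
\item simple polygonal paths $\pi^\pm$ from $\partial\D$ to $w^\pm$.
\end{itemize}
We require that $\dist(\pi^-,U\cup\pi^+)$ and $\dist(U\cup\{w^-\},\partial\D)$ be at least $100\delta$.

Given a field, let $\Nc_U$ be the set of negative vertices of $U$ which are joined, by a negative path in $U$, to a neighbor of $U^c$. Run the walk from $w^+$ until it is adjacent to $\Nc_U$ or to $U^c$, and let $X$ be its final position. We say that there is an \emph{$\eps$-seed} if some connected set $P$ of negative vertices satisfies both conditions below.
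\begin{itemize}
\item $P$ meets $U$ and $B(w^-,\delta)$, and is at distance at least $10\delta$ from $\pi^+\cup\partial\D$.
\item The walk satisfies $E_{w^+}[\varphi(X);\ X\text{ is adjacent to }P]\ge\lambda-\eps$.
\end{itemize}
This event does not involve the field near $\partial\D$. Blueprints are transported to other discs by scaling and translation.

\begin{lemma}\label{lem:seed}
For every $\eps>0$, there exist $c>0$ and a finite family of blueprints with the following property. For every closed disc $B\subset D$ and all large $n$, one of these blueprints is such that the zero-boundary GFF in $B$ has an $\eps$-seed with probability at least $c$.
\end{lemma}

\begin{proof}
Enumerate the blueprints, and suppose that the lemma fails. For each $k$, there are then a disc and arbitrarily large $n$ for which each of the first $k$ blueprints has probability below $1/k$. By rescaling and diagonal extraction, we get an admissible sequence in $\D$ along which every blueprint has probability tending to $0$. By \eqref{eq:CM}, the same is true with boundary values $\pm\lambda$ on two half-circles, in either order: it suffices to shift by their harmonic extension times a cutoff function.

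We apply Section~\ref{sec:limits} to this new sequence, with the uniform point $x$ introduced there. By Lemma~\ref{lem:sum}, it is impossible that a.s.\ $|\xi|\le\lambda-\eps/2$ a.e.\ on $I$. So with positive probability, $x\in I$ and $|\xi(x)|>\lambda-\eps/2$. Changing $\varphi$ to $-\varphi$ if necessary, we may assume that this happens with $x<W_\tau$. Almost surely, $h\to\xi(x)$ along the vertical ray to $x$, and $h^{(2)}$ has a finite limit along this ray. Each of the following choices can be made while keeping a positive probability.

Let $y:=g_\tau^{-1}(x)\in\D$. Choose a nontrivial arc of $\gamma[0,\tau]$ inside $\D$ which contains the part bordering $\Omega_n(\rho)$ for small $\rho$. Let $w^-\ne y$ be a point of this arc, and let $P$ be the negative side of the corresponding arc of $\gamma_n$. Take a simple path in the slit domain from $\partial\D$ to $y$ which ends with the preimage of the vertical ray. Its closure does not disconnect $\D$, so there is a path $\pi^-$ from $\partial\D$ to $w^-$ which avoids it. Let $U$ be a small disc around $y$ which avoids $\pi^-$.

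Next, choose $\rho$ so that $\Omega_n(\rho)$ lies well inside $U$. By Lemma~\ref{lem:cross}, choose $\rho'\ll\rho$ so that no negative path crosses $\Omega_n(\rho)\setminus\Omega_n(\rho')$. The boundary of $\Omega_n(\rho)$ along $\gamma_n$ is lined with positive vertices, so $\Nc_U$ does not enter $\Omega_n(\rho')$. As long as the walk stays in $\Omega_n(\rho'/2)$, it is therefore stopped exactly when it hits $V_{\tau_n}^+$, at a vertex adjacent to $P$. Moreover $\varphi(X)\ge0$ whenever $X$ is adjacent to $P$ but not to $U^c$, and the remaining stopped walks which are adjacent to $P$ have vanishing probability as $n\to\infty$ (we may take $\partial U$ to meet $\gamma$ in a set of zero harmonic measure). Their contribution is negligible by Lemma~\ref{lem:values}.

Take $w^+:=g_\tau^{-1}(x+is)$ with $s\ll\rho'$. By Cauchy--Schwarz, for large $n$,
\[
E_{w^+}[\varphi(X);\ X\text{ is adjacent to }P]\ge h(w^+)-C\big(h^{(2)}(w^+)\,s/\rho'\big)^{1/2}-\eps/10\ge\lambda-\eps.
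\]
Let $\pi^+$ be the chosen path, stopped at $w^+$, and take $\delta$ small. All these conditions are stable under small perturbations, so the data can be taken rational. As there are countably many blueprints, one of them has probability bounded away from $0$ along a subsequence. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}\label{sec:lower}

Suppose that the proposition fails. Then there are $z\in D$ and $\eps,p>0$ such that the following holds with probability at least $4p$: the point $z$ is on the left of $\gamma$, the path $\beta$ first hits $\gamma\cup\partial D$ at distance more than $2\eps$ from $\partial D$, and $\lim h_\infty(\beta)<\lambda-6\eps$.

We use three scales $r_0\gg r_1=Rr\gg r$, where $R$ is a large constant chosen below. Throughout, $r_0$ is small, $r$ is small depending on $r_0$, and $n$ is large along the subsequence. \emph{No constant depends on $r_0$, $r$ or $n$.}

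\subsubsection*{Step 1: labels}
Fix a small $\theta>0$ and a large $\Lambda$. A \emph{label} is a pair $\ell=(z_0,z_1)$ with $z_i\in\theta r_i\Z^2$, $|z_0-z_1|\le\Lambda r_0$ and $\dist(z_1,\partial D)\ge\eps$. Let $T$ be the time at which $\beta$ hits $B(z_1,\theta r_1)$. Let $E_\ell$ be the event that
\begin{itemize}
\item $\beta[0,T]$ lies on the left of $\gamma_n$ and meets $B(z_0,\theta r_0)$;
\item $r_i/2<\dist(z_i,\gamma_n)<2r_i$ for $i=0,1$.
\end{itemize}
Take $z_i$ next to the position of $\beta$ when it first comes within distance $r_i$ of $\gamma$. Beurling's estimate (for the choice of $\Lambda$) and Harnack's inequality (for the choice of $\theta$) show that
\begin{equation}\label{eq:low}
\sum_\ell\Pb[E_\ell,\ h_\infty(z_0)<\lambda-5\eps]\ge p.
\end{equation}
Let $N$ be the number of labels for which $\beta[0,T]$ lies on the left of $\gamma_n$ and $\dist(z_1,\gamma_n)\le20r_1$. After each such time $T$, with probability at least $c$, the path $\beta$ hits $\gamma_n$ before moving by $Cr_1$. Hence $\Eb N^2\le C$.

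\subsubsection*{Step 2: sites and shifts}
On $E_\ell$, let $y_0$ be a point of $\gamma_n$ nearest to $z_1$, and let $1\le j\le K:=\lfloor R/100\rfloor$. Move from $z_1$ straight towards $y_0$, until the circle of radius $10jr$ around $y_0$. Then follow this circle until the first point $w_j$ at distance $r$ from $\gamma_n$. Let $y_j\in\gamma_n$ be nearest to $w_j$, and let $x_j\in r\Z^2$ be nearest to $y_j$. The points $x_j$ are distinct.

Let $B_j$ be the disc of radius $r/10$ centered at a point of $\frac r{100}\Z^2$ nearest to $(w_j+y_j)/2$. The concentric disc $3B_j$ is on the left of $\gamma_n$. We equip $B_j$ with the blueprint given by Lemma~\ref{lem:seed}.

Extend $\pi^+$ and $\pi^-$ disjointly inside $2B_j$, up to the segment $[w_j,y_j]$. Continue $\pi^-$ along this segment to $y_j$. Continue $\pi^+$ to $w_j$, and then back to $z_1$ along the path used above. These two extensions stay apart, because the path from $z_1$ to $w_j$ does not enter the interior of $B(y_j,r)$. We now choose two polygonal curves, with small tolerances.
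\begin{itemize}
\item The curve $\Gamma^-$ makes a closed loop around $w^-$, runs along $\pi^-$, and makes a small closed loop around $y_j$. A path which follows it as in Lemma~\ref{lem:tube} contains a circuit around $w^-$ which any seed $P$ must meet, and then reaches $V^+$.
\item The curve $\Gamma^+$ goes closely around $\pi^+\cup B(z_1,2\theta r_1)$. A path which follows it contains a circuit surrounding a neighborhood of this set.
\end{itemize}
Let $f^\pm$ be the bumps of $\Gamma^\pm$, with widths equal to the tolerances. We take these so small that the following holds. The two supports are disjoint. The support of $f^-$ avoids $U$ and lies in $B(x_j,2r)$. The support of $f^+$ lies on the left of $\gamma_n$, away from $\gamma_n$, and avoids any seed $P$.

We round the curves to a fine grid. Up to translation and scaling by $r$, there are then finitely many possibilities for $\Gamma^-$, independently of $R$. For each label, there are at most $C(R)$ possibilities for the pair $(\Gamma^+,\Gamma^-)$. The shift that we will apply is
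\[
f:=M'f^+-Mf^-,
\]
where the constants $M,M'$ are chosen in the next step.

\subsubsection*{Step 3: the shift is often harmless}
Define a measure on triples (label, site, configuration) by
\[
\Qb[\,\cdot\,]:=\sum_\ell\frac1K\sum_{j=1}^K\Pb[E_\ell\cap\,\cdot\,].
\]
Its total mass is at most $\Eb N\le C$. Since $E_\ell$ depends only on $\beta$ and $\gamma_n$, any estimate conditional on $\gamma_n$ holds under $\Qb$ up to a constant.

In $B_j$, the field is a zero-boundary GFF plus a harmonic function. Multiply the latter by a cutoff function which equals $1$ on the region relevant for seeds. By \eqref{eq:ground} and Lemma~\ref{lem:values}, the product has bounded expected energy given $\gamma_n$. After discarding $\Qb$-mass $p/2$, we may assume that this energy is bounded. Then \eqref{eq:low}, \eqref{eq:CM} and Lemma~\ref{lem:seed} give
\begin{equation}\label{eq:c1}
\Qb[h_\infty(z_0)<\lambda-5\eps\text{ and $B_j$ contains an $\eps$-seed}]\ge c_1,
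\end{equation}
with $c_1>0$ independent of $R$. We now discard five events, each of $\Qb$-mass at most $c_1/10$.

\medskip\noindent\emph{(a)} By Lemma~\ref{lem:tube}, we can choose $M$, independently of $R$, and assume that some path in $\{\varphi<M\}$ follows $\Gamma^-$.

\medskip\noindent\emph{(b)} For $x\in r\Z^2$, let $f_x$ be the bump of $B(x,2r)$ with width $r$. By \eqref{eq:bump}, we can choose $H$, independently of $R$, and assume that $|\Ec(\varphi,f_{x_j})|\le H$. We also take $H$ so large that $\Ec(f_x)\in[1/H,H]$.

\medskip\noindent\emph{(c)} Having revealed $\gamma_n$, reveal the interface of $\varphi+f$. Let $\Delta h$ be the resulting change, at $z_0$, of the harmonic extension of $\varphi$. Let $\Delta G$ be the decrease of the Green's function at $z_0$. By \eqref{eq:mart}, the event $\{\Delta h>\eps/2,\ \Delta G\le\eta\}$ has conditional probability at most $e^{-\eps^2/(8\eta)}$, whatever $f$ is. We choose $\eta$ small, independently of $R$, and discard this event.

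\medskip\noindent\emph{(d)} Let $J$ be the Green's function at $(z_0,z_0)$ of the unrevealed vertices on the left of $\gamma_n$, minus that of $B(z_0,r_0/10)$. On $E_\ell$ we have $J\in[c_0,C_0]$, and we may assume that $\eta<\min(c_0,1)$. Define
\[
\Psi_\ell(\varphi):=\mathbf 1\{\beta[0,T]\text{ lies on the left of }\gamma_n\}\,\big(1+\min(J^+,C_0)\big).
\]
For fixed $\beta$, this is an increasing function of $\varphi$ which depends only on $\gamma_n$. Let $f_*$ be the bump of $B(z_1,5r_1)$ with width $2r_1$. The sum of the $f_x$ over $x\in r\Z^2\cap B(z_1,5r_1)$ is at most $Cf_*$. By \eqref{eq:bump} and the sentence following it,
\[
\sum_\ell\Eb[\Psi_\ell\,\Ec(\varphi,f_*)]\le C\,\Eb N\le C.
\]
As the $x_j$ are distinct, Lemma~\ref{lem:piv} gives
\[
\Qb\big[\Psi_\ell(\varphi)-\Psi_\ell(\varphi-Mf_{x_j})\ge\eta,\ |\Ec(\varphi,f_{x_j})|\le H\big]\le\frac{C(M,H)}{\eta K}.
\]
We now fix $R$ large, and discard this event.

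\medskip\noindent\emph{(e)} By Lemma~\ref{lem:tube} and \eqref{eq:bump}, we can finally choose $M'$ and $H'$, and assume that some path in $\{\varphi>-M'\}$ follows $\Gamma^+$ and that $|\Ec(\varphi,f)|\le H'$.

\medskip
The part of the event in \eqref{eq:c1} which remains has $\Qb$-mass at least $c_1/2$. We call its elements \emph{successful}.

\subsubsection*{Step 4: the shifted field}
Consider a successful triple, and use primes for objects associated with $\varphi':=\varphi+f$. The support of $f^+$ avoids $\Cc^-$. So the negative cluster grows, and the region on the left of the interface shrinks.

On the other hand, $f\ge-Mf_{x_j}$, so (d) gives $\Psi_\ell(\varphi')>\Psi_\ell(\varphi)-\eta$. Thus $\beta[0,T]$ is still on the left of $\gamma_n'$, and $\Delta G<\eta$. For $\eta$ small, the latter forces $\dist(z_0,\gamma_n')\ge r_0/4$.

The function $f$ is supported in $B(z_1,10r_1)$. The walk from $z_0$ hits this disc before $V^+$ with probability tending to $0$ as $r\to0$. So the harmonic extension of $f$ is at most $\eps/2$ at $z_0$. By (c),
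\[
h'_\infty(z_0)\le h_\infty(z_0)+\eps\le\lambda-4\eps.
\]

By (e), a positive circuit of $\varphi'$ surrounds a neighborhood of $\pi^+\cup B(z_1,2\theta r_1)$. This neighborhood contains $\beta(T)$, so it lies on the left of $\gamma_n'$. By (a), a negative path of $\varphi'$ joins $\Cc^-$ to $P$. As $P$ remains negative, it belongs to the new negative cluster.

Since $f\ge0$ on $U$, the part of this cluster in $U$ is contained in the set $\Nc_U$ of the original field. The walk from $w^+$ therefore does not hit $(V^+)'$ before reaching $X$. If $X$ is adjacent to $P$, then $X\in(V^+)'$ and $\varphi'(X)\ge\varphi(X)$. All values on $(V^+)'$ are positive, so
\[
h'_\infty(w^+)\ge\lambda-\eps.
\]

\subsubsection*{Step 5: conclusion}
Let $E'_\ell$ be the event that the following conditions hold.
\begin{itemize}
\item The path $\beta[0,T]$ lies on the left of $\gamma_n$ and meets $B(z_0,\theta r_0)$.
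\item We have $r_0/4\le\dist(z_0,\gamma_n)\le2r_0$, $\dist(z_1,\gamma_n)\le2r_1$ and $h_\infty(z_0)\le\lambda-4\eps$.
\item For one of the finitely many possible paths $\pi^+$, the above neighborhood of $\pi^+\cup B(z_1,2\theta r_1)$ lies on the left of $\gamma_n$, and $h_\infty(w^+)\ge\lambda-\eps$.
\end{itemize}
Step 4 shows that $(\varphi+f,\beta)\in E_\ell'$ for every successful triple. For each label there are boundedly many shifts $f$. They have bounded energy, and $|\Ec(\varphi,f)|\le H'$ on successful triples. By \eqref{eq:CM},
\[
\sum_\ell\Pb[E'_\ell]\ge c.
\]

Given $E'_\ell$, with probability at least $c$, the path $\beta$ continues after time $T$ along $\pi^+$, to a point very close to $w^+$. By Harnack's inequality, the following event $O_n$ then occurs. Before hitting $\gamma_n\cup\partial D_n$, the path $\beta$ visits a point at distance between $r_0/5$ and $3r_0$ from $\gamma_n$ where $h_\infty\le\lambda-3\eps$. Later, it visits a point at distance at least $cr$ from $\gamma_n$ where $h_\infty\ge\lambda-2\eps$. Consequently
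\[
c\le\Eb[N\mathbf 1_{O_n}]\le C\,\Pb[O_n]^{1/2}.
\]

Let $n\to\infty$. In the limit, with probability at least some $c>0$ independent of $r_0$, the process $h_\infty(\beta)$ increases by $\eps$ after $\beta$ first comes within distance $3r_0$ of $\gamma$, and before it hits $\gamma\cup\partial D$. But $h_\infty(\beta)$ converges a.s.\ at this hitting time, so the probability tends to $0$ as $r_0\to0$. This contradiction proves Proposition~\ref{prop:lower}. \qed

\end{document}
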